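\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CP}{\mathbb C\mathbf P^{\infty}_{-1}}
\newcommand{\sM}{\mathscr M}
\newcommand{\sP}{\mathscr P}
\newcommand{\sS}{\mathscr S}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\smin}{\smallsetminus}
\newcommand{\ep}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\title{Surfaces in a space with solvable fundamental group:\\ the Madsen--Weiss theorem with optimal slope}
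\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Madsen--Weiss theorem computes the homology of the moduli space of surfaces of infinite genus. For surfaces of finite genus $g$ mapping to a space $X$, a version with the optimal stable range, of slope $2/3$, was known when $X$ is simply connected. We prove such a version whenever $\pi_1X$ is solvable of finite rank, for instance polycyclic or finite solvable. The only effect of the fundamental group on the range is to replace $g$ by $g-\ell$, where $\ell$ is the sum of the ranks in an abelian series for $\pi_1X$. The slope and the shift are both best possible, and the statement fails for general fundamental groups. The proof rests on a sharp acyclicity theorem for the poset of subsurfaces on which a homomorphism to a solvable group is trivial.
\end{abstract}

\section{Introduction: Results and methods}

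\subsection{Main result}

Fix a connected CW complex $X$ with base point $x_0$ and fundamental group $G$. Write $F=F_{g,b}$ for a compact connected oriented surface with genus $g$ and $b\ge0$ boundary circles. Let $\Diff(F)$ be its group of orientation preserving diffeomorphisms relative to the boundary, and put $\Gamma_{g,b}=\pi_0\Diff(F)$. Given $\gamma\colon\partial F\to X$, the moduli space of surfaces in $X$ with boundary $\gamma$ is the Borel construction
\[ \sM_{g,b}(X;\gamma)=\map(F,X;\gamma)_{h\Diff(F)} \]
on the space of extensions of $\gamma$. The maps $F\to X$ which are surjective on $\pi_1$ form a union of components $\sM^s_{g,b}(X;\gamma)$. Nothing is lost by concentrating on these, since every other map lifts to a covering space of $X$.

Let $\CP$ be the Thom spectrum of the negative of the tautological line bundle on $\mathbb CP^\infty$. We have $\pi_0(\CP\wedge X_+)=\ZZ\oplus H_2(X)$, where the first summand records half the Euler characteristic. Let
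\[ E(X)\subset\Omega^\infty(\CP\wedge X_+) \]
be the union of the components in $0\oplus H_2(X)$. If $\gamma$ is null-homologous, the Pontryagin--Thom construction gives a map
\[ \alpha\colon \sM^s_{g,b}(X;\gamma)\lra E(X), \]
which is recalled in section~\ref{subsec-boundary}.

For $X$ a point, Madsen and Weiss \cite{MW} proved that $\alpha$ becomes a homology equivalence as $g\to\infty$. By Harer's stability theorem \cite{Harer}, as sharpened in \cite{Boldsen,RW,GKRW}, it is then an isomorphism on $H_d$ for $3d\le 2g-2$. Cohen and Madsen \cite{CM} extended the theorem to simply connected $X$, and Boldsen \cite{Boldsen} and Randal-Williams \cite{RW} obtained the slope $2/3$ in that generality. Galatius and Randal-Williams \cite{GRW} proved the statement in infinite genus for every $X$, indeed for every tangential structure. Their theorem gives no range for surfaces.

The ranges known for $G\ne1$ have slopes that depend on $G$. For $X=BG$ and $b=1$, Putman \cite{Putman} proved that $H_d$ is stable for
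\begin{equation}\label{eqn-putman}
g\ge (r+2)d+2r+2,
\end{equation}
where $r$ is the rank of $G$ if $G$ is finitely generated abelian, and $r=|G|$ if $G$ is finite. Stability for finite $G$ in the presence of branch points is treated in \cite{CLP}.

We say that an abelian group has rank at most $r$ if each of its finitely generated subgroups can be generated by $r$ elements. Let $\ell(G)$ be the least value of $r_1+\dots+r_k$ over all subnormal series
\[ 1=G_0\lhd G_1\lhd\dots\lhd G_k=G \]
in which $G_i/G_{i-1}$ is abelian of rank $r_i$. Thus $\ell(G)$ is finite exactly when $G$ is solvable of finite rank. This includes all polycyclic groups and the solvable Baumslag--Solitar groups. For a finite solvable group, $\ell(G)\le\log_2|G|$. Put $\ep=1$ if $X$ is aspherical and $\ep=0$ otherwise.

\begin{thm}\label{thm-main}
Suppose that $G$ is finitely generated, that $\ell=\ell(G)$ is finite and that $\gamma$ is null-homologous. For all $g,b\ge0$ the homomorphism
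\[ \alpha_*\colon H_d(\sM^s_{g,b}(X;\gamma);\ZZ)\lra H_d(E(X);\ZZ) \]
is bijective if $3d\le 2(g-\ell)-3+\ep$, and surjective if $3d\le 2(g-\ell)+\ep$.
\end{thm}

For aspherical $X$ this is exactly the best known range for mapping class groups, with $g-\ell$ in place of $g$. We show in section~\ref{subsec-limits} that the slope $2/3$ cannot be improved for any $X$, and that the shift by $\ell$ cannot be reduced when $X$ is a torus.

One would like to have such a theorem with no hypothesis on $G$. That is impossible: for $X$ a closed surface of genus two, it fails whatever the value of $\ell$. It may still hold for all virtually solvable groups of finite rank. We have not been able to decide this, and the first open case is that of the non-abelian finite simple groups. What we can prove is a range whose slope depends only on the index of a solvable normal subgroup.

\begin{thm}\label{thm-virtual}
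Suppose that $G$ is finitely generated and has a normal subgroup $N$ of finite index $q\ge2$ with $\ell=\ell(N)$ finite. Let $\gamma$ be null-homologous. Then $\alpha_*$ is bijective in degree $d$ if $(q+1)(d+2)\le g+1-\ell$, and surjective if $(q+1)(d+1)\le g+1-\ell$.
\end{thm}

\subsection{A group theoretic formulation}

Take $X=BG$ and $b=1$, with the base point of $F$ on the boundary. The components of $\map(F,BG;\gamma)$ are contractible. They correspond to the homomorphisms $\mu\colon\pi_1F\to G$ with a prescribed value on the boundary loop. The component of $\mu$ in the moduli space is therefore a classifying space for the stabilizer $\Gamma_{g,1}(\mu)$ of $\mu$ in $\Gamma_{g,1}$. These stabilizers are the partial Torelli groups of \cite{Putman}. Theorem~\ref{thm-main} specializes as follows.

\begin{cor}
Let $\mu\colon\pi_1F_{g,1}\to G$ be surjective, with $\ell=\ell(G)$ finite, and let $E_0(BG)$ be a component of $E(BG)$. Then
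\[ H_d(\Gamma_{g,1}(\mu);\ZZ)\cong H_d(E_0(BG);\ZZ)\qquad\text{for}\quad g\ge\tfrac32d+\ell+1. \]
If $g>\ell$, two surjections with the same boundary value lie in the same $\Gamma_{g,1}$--orbit if and only if their difference class in $H_2(G)$ vanishes.
\end{cor}

The difference class is the class of the closed surface obtained by gluing the two surfaces along their boundary. The first statement should be compared with~\eqref{eqn-putman}. The second is an effective form, for these groups, of the stable classification of Dunfield and Thurston \cite{DT}.

If $X$ has finite type, the rational cohomology of a component of $E(X)$ is the free graded commutative algebra on the part of $H^{*+2}(\mathbb CP^\infty\times X;\QQ)$ with $*>0$. For $X=BG$ with $G$ finite, this is the polynomial algebra on the Miller--Morita--Mumford classes. In that case, for $g\ge2$, the space $\sM^s_{g,0}(BG)$ is the homotopy type of the moduli stack of connected unramified $G$--covers of curves of genus $g$; compare \cite[\S11.5]{LL}. We obtain Mumford's conjecture for these stacks, with the optimal slope.

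\begin{cor}
Let $G$ be finite and solvable. Each component of the moduli stack of connected unramified $G$--covers of curves of genus $g\ge2$ has the rational cohomology $\QQ[\kappa_1,\kappa_2,\dots]$ in degrees $d$ with $3d\le 2(g-\ell(G))-2$.
\end{cor}

\subsection{Outline of proof}

Suppose that $b\ge1$ and mark an arc $I$ in $\partial F$. A \emph{block} is a subsurface with a single boundary circle which meets $\partial F$ in $I$. For $\mu\colon\pi_1F\to G$, let $\sS^\mu(F)$ be the poset of isotopy classes of blocks of positive genus on whose fundamental group $\mu$ is trivial. The heart of the paper is the following result, proved in section~\ref{sec-conn}.

\begin{thm}\label{thm-acyclic}
For every $\mu\colon\pi_1F_{g,b}\to G$ with $b\ge1$, we have $\tilde H_i(\sS^\mu(F_{g,b});\ZZ)=0$ for $i\le g-\ell(G)-2$.
\end{thm}

Subsurfaces on which $\mu$ is trivial also underlie Putman's proof. He uses subsurfaces of one fixed genus, and his connectivity bounds have slopes depending on $G$. We allow all genera at once. The advantage is that the loss of connectivity becomes additive in group extensions, which reduces the problem to cyclic groups.

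For $G=\ZZ$ we show that the loss is at most one. The essential input here is Minahan's theorem \cite{Minahan} on the complex of homologous curves. For a finite cyclic group we cover $\sS^\mu$ by the posets belonging to the integral lifts of $\mu$. An intersection of $k$ of these posets loses $k$ dimensions, but it sits over a $(k-1)$--simplex of the nerve, so the net loss is again one. Each of these steps is an application of a single nerve lemma, which is proved in the appendix.

Gluing a one--holed torus to $F$ along $I$, with the constant map to $X$, defines a stabilization map $\sigma\colon\sM_{g,b}(X;\gamma)\to\sM_{g+1,b}(X;\gamma)$. For a map $u$ we write $H_d(u)$ for the integral homology of the target relative to the source.

\begin{thm}\label{thm-stability}
For $b\ge1$ and any $\gamma$, we have $H_d(\sigma)=0$ for $3d\le2(g-\ell(G))+\ep$.
\end{thm}

The proof is in section~\ref{sec-stab}. A block on which the map to $X$ kills $\pi_1$ lifts to the universal cover of $X$, where stability is known, and theorem~\ref{thm-acyclic} allows us to transfer that stability to $X$. This is a concrete version of the method of cells of Galatius, Kupers and Randal-Williams \cite{GKRW}. In section~\ref{sec-proof} we identify the limit by means of \cite{GRW} and then pass to closed surfaces.

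\section{Blocks and their posets}\label{sec-blocks}

\subsection{Language}

For a chain complex $C$, let $\tau(C)$ be the least degree in which $C$ has nonzero homology, or $\infty$ if there is none. For a poset $P$, let $T(P)$ be the reduced chain complex of its nerve, shifted up by one. A basis of $T(P)$ in degree $k\ge0$ consists of the chains with $k$ elements. Put $\tau(P)=\tau(T(P))$. Then $\tau(P)\ge n$ means that $\tilde H_i(P)=0$ for $i\le n-2$.

We always have $\tau(P)\ge0$, and $\tau(P)=\infty$ when $P$ has a least or a greatest element. A simplicial complex is identified with its poset of simplices. The boundary of a simplex with $k$ vertices has $\tau=k-1$.

In sections~\ref{sec-blocks} to~\ref{sec-stab}, surfaces are compact, connected and oriented, and they have a marked closed arc $I$ in the boundary. Fundamental groups are based at an endpoint of $I$. Isotopies fix the boundary, and corners are smoothed without comment.

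\begin{dfn}
A \emph{block} in $F$ is a compact connected subsurface $U$ whose boundary is a single circle $I\cup a$, where $a$ is an arc with interior in the interior of $F$. We write $F\smin U$ for the closure of the complement, with marked arc $a$. Let $\sP(F)$ be the set of isotopy classes of blocks, ordered by inclusion of representatives. Its least element is the unique class of genus zero. Let $\sS(F)$ be the subposet of blocks of positive genus.

For $\mu\colon\pi_1F\to G$, let $\sP^\mu(F)\subset\sP(F)$ and $\sS^\mu(F)\subset\sS(F)$ consist of the $U$ with $\mu(\pi_1U)=1$. We use the same letter $\mu$ for its restrictions to subsurfaces.
\end{dfn}

We rely on the usual consequences of the bigon criterion and of the classification of surfaces; see \cite{FM} and \cite[\S4]{GKRW}. A chain of blocks has nested representatives, unique up to isotopy. More generally, the blocks, arcs or curves which can be isotoped into an essential subsurface are classified by their isotopy classes in that subsurface. Since $\pi_1F=\pi_1U*\pi_1(F\smin U)$, we have for $U\in\sP^\mu(F)$
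\[ \sP^\mu(F)_{\le U}\cong\sP(U),\qquad \sP^\mu(F)_{\ge U}\cong\sP^\mu(F\smin U). \]
The group $\Diff(F)$ acts transitively on the classes of blocks of a given genus. The inclusion of $\Diff(U)\times\Diff(F\smin U)$ in the stabilizer of the class of $U$ is a homotopy equivalence. Indeed it is bijective on $\pi_0$, and all components are contractible \cite{ES}.

If $U$ is a block of genus $h\ge1$, the nerve of $\sS(F)_{<U}$ is the complex of arcs with endpoints $\partial I$ which split $U$ into two pieces of positive genus. This is the $E_1$--splitting complex of \cite[Thm.~3.4]{GKRW}, which is shown there to be $(h-3)$--connected. Thus
\begin{equation}\label{eqn-split}
\tau(\sS(F)_{<U})\ge h-1.
\end{equation}

\begin{dfn}
Let $c\ge0$ and $m\ge1$ be integers. A group $G$ has \emph{type $(c,m)$} if
\begin{equation}\label{eqn-type}
\tau(\sS^\mu(F))\ge\lfloor (g-c)/m\rfloor
\end{equation}
for every $g$ and every homomorphism $\mu\colon\pi_1F\to G$, where $F=F_{g,1}$.
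\end{dfn}

The trivial group has type $(0,1)$, because $\sS(F_{g,1})$ has a greatest element when $g\ge1$.

Our general tool is lemma~\ref{lem-nerve}. It concerns posets $P,Q$ and a relation of \emph{compatibility} between their elements, which persists when either element is made smaller. Write $Q_x$ for the elements of $Q$ compatible with $x\in P$, and $P_y$ for the elements of $P$ compatible with $y\in Q$. The lemma says that $\tau(P)\ge n$ provided that
\begin{itemize}
\item[(N1)] $\tau(Q)\ge n$;
\item[(N2)] $\tau(P_{<x})+\tau(Q_x)+1\ge n$ for all $x\in P$;
\item[(N3)] $\tau(Q_{<y})+\tau(P_y)\ge n$ for all $y\in Q$.
\end{itemize}

\subsection{Introducing more boundary circles}

\begin{lem}\label{lem-boundaries}
If $G$ has type $(c,m)$, then~\eqref{eqn-type} holds for all $\mu\colon\pi_1F\to G$ with $F=F_{g,b}$ and $b\ge1$. In particular $\tau(\sS(F_{g,b}))\ge g$.
\end{lem}

\begin{proof}
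We argue by induction on $-\chi(F)$, and we may assume that $b\ge2$. Choose $b_0\notin I$ on the boundary circle containing $I$, and choose $b_1$ on a different boundary circle. Let $\sB(F)$ be the complex of isotopy classes of systems of arcs from $b_0$ to $b_1$ which have disjoint interiors and connected complement. Harer proved that $\sB(F)$ is $(2g-1)$--connected; see \cite[Thm.~1.4]{Harer} and \cite[\S4]{Wahl}. Hence $\tau(\sB(F))\ge2g+1$.

Take $P=\sS^\mu(F)$ and $Q=\sB(F)$, and let $n=\lfloor(g-c)/m\rfloor$, so that $n\le g$. Call a block and a system compatible if they have disjoint representatives. Then (N1) holds. If $U\in P$ has genus $h$, then $Q_U=\sB(F\smin U)$. By~\eqref{eqn-split} the sum in (N2) is at least
\[ (h-1)+(2g-2h+1)+1\ge g+1. \]

Let $y$ be a system of $k$ arcs and let $F_y$ be the surface cut open along $y$, so that $P_y=\sS^\mu(F_y)$. The first cut joins two boundary circles and leaves the genus unchanged. Every further cut lowers the genus by at most one. So $F_y$ has genus at least $g-k+1$. By induction the sum in (N3) is at least
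\[ k-1+\lfloor(g-k+1-c)/m\rfloor\ge n. \qedhere \]
\end{proof}

\subsection{Curves between two boundary circles}

Let $C$ be a surface of genus $h\ge1$ with two boundary circles, $\partial_0\supset I$ and $\partial_1$. Let $\sL(C)$ be the set of isotopy classes of simple closed curves which separate $\partial_0$ from $\partial_1$ and are not parallel to the boundary. Such a curve $\delta$ cuts $C$ into $C_\delta^-\supset\partial_0$ and $C_\delta^+\supset\partial_1$. We order $\sL(C)$ by inclusion of $C^-_\delta$. Two curves are then comparable exactly when they can be made disjoint.

The next estimate belongs to the results of Looijenga \cite{Looijenga} on separating curves. We include a proof of the form we need.

\begin{lem}\label{lem-between}
$\tau(\sL(C))\ge h-1$.
\end{lem}

\begin{proof}
We use induction on $h$. Take $P=\sL(C)\op$, $Q=\sS(C)$ and $n=h-1$. Call $\delta$ and $U$ compatible if $U$ can be isotoped into $C^-_\delta$. Lemma~\ref{lem-boundaries} gives (N1).

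If $C_\delta^-$ has genus $k$, then $P_{<\delta}=\sL(C^+_\delta)\op$ and $Q_\delta=\sS(C^-_\delta)$. So the sum in (N2) is at least $(h-k-1)+k+1$.

If $U$ has genus less than $h$, the curve bounding a regular neighborhood of $\partial_0\cup U$ is a greatest element of $P_U$. If $U$ has genus $h$, then $\tau(Q_{<U})\ge h-1$ by~\eqref{eqn-split}. In both cases (N3) holds.
\end{proof}

\section{The connectivity problem}\label{sec-conn}

In this section $F=F_{g,1}$.

\subsection{Extensions}

\begin{prp}\label{prp-extension}
Let $N$ be a normal subgroup of $G$. If $N$ has type $(c,1)$ and $G/N$ has type $(c',m)$, then $G$ has type $(c+c',m)$.
\end{prp}

\begin{proof}
Given $\mu\colon\pi_1F\to G$, let $\bar\mu$ be the induced homomorphism to $G/N$. Take $P=\sS^\mu(F)$, $Q=\sS^{\bar\mu}(F)\op$ and $n=\lfloor(g-c-c')/m\rfloor$. Call $U\in P$ and $V\in Q$ compatible if $U\le V$ as blocks. Condition (N1) follows from the hypothesis on $G/N$. Condition (N2) holds because $U$ is a greatest element of $Q_U$.

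Let $V\in Q$ have genus $h$. Then $\mu(\pi_1V)\subset N$, and
\[ P_V=\sS^\mu(V),\qquad Q_{<V}=\sS^{\bar\mu}(F\smin V)\op. \]
The sum in (N3) is therefore at least $\lfloor(g-h-c')/m\rfloor+\max(0,h-c)$, which is at least $n$.
\end{proof}

\subsection{The infinite cyclic group}

Let $v\in H_1(F)$ be primitive. Let $\sH_v(F)$ be the simplicial complex whose vertices are the isotopy classes of simple closed curves which can be oriented so as to represent $v$. Vertices span a simplex if they have disjoint representatives. The same definition applies to the closed surface $\bar F$ obtained by attaching a disk to $F$.

\begin{thm}[Minahan \cite{Minahan}]\label{thm-minahan}
For $g\ge2$ we have $\tilde H_i(\sH_v(\bar F);\ZZ)=0$ for $i\le g-3$.
\end{thm}

As $H_1(F)=H_1(\bar F)$, the complex $\sH_v(F)$ is the full preimage of $\sH_v(\bar F)$ under the forgetful map from the curve complex of $F$ to that of $\bar F$. For $g\ge2$ the fibers of this simplicial map are trees \cite[Thm.~7.1]{KLS}. Hence $\sH_v(F)\simeq\sH_v(\bar F)$ and
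\begin{equation}\label{eqn-homologous}
\tau(\sH_v(F))\ge g-1.
\end{equation}
This inequality is trivially true for $g=1$ as well.

The curves of a simplex $s$ of $\sH_v(F)$ cut $F$ into pieces which are arranged in a cycle. Let $D(s)$ be the piece containing $\partial F$. It has three boundary circles. Let $Q_v(F)$ be the set of isotopy classes of the subsurfaces $D(s)$, ordered by \emph{reverse} inclusion. For $D\in Q_v(F)$, the closure $C$ of the complement of $D$ has two boundary circles. If $C$ has genus $h\ge0$, then $D$ has genus $g-1-h$.

\begin{lem}\label{lem-spans}
We have $\tau(Q_v(F))\ge g-1$. With the notation just introduced, we also have $\tau(Q_v(F)_{<D})\ge h$.
\end{lem}

\begin{proof}
The map $s\mapsto D(s)$ preserves order. The preimage of $Q_v(F)_{\le D}$ consists of the simplices whose curves all lie in $C$. A curve in $C$ represents $\pm v$ exactly when it separates the two boundary circles of $C$. So this preimage is a point if $h=0$. If $h\ge1$, it is the join of the nerve of $\sL(C)$ with the edge spanned by the two boundary circles.

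In either case the preimage is contractible. By Quillen's fiber lemma \cite{Quillen} we get $Q_v(F)\simeq\sH_v(F)$, and the first claim follows from~\eqref{eqn-homologous}.

The fiber lemma also shows that $Q_v(F)_{<D}$ is homotopy equivalent to its preimage. For $h\ge1$ this preimage consists of the simplices in $C$ which do not contain both boundary circles, so it is the suspension of $\sL(C)$. Now apply lemma~\ref{lem-between}. For $h=0$ there is nothing to prove.
\end{proof}

\begin{prp}\label{prp-Z}
The group $\ZZ$ has type $(1,1)$.
\end{prp}

\begin{proof}
Let $\mu\colon\pi_1F\to\ZZ$. The case $\mu=0$ is that of the trivial group. Otherwise we may assume that $\mu$ is surjective, since only its kernel matters. Then $\mu$ is the intersection number with a primitive class $v$.

Take $P=\sS^\mu(F)$, $Q=Q_v(F)$ and $n=g-1$. Call $U$ and $D$ compatible if $U$ can be isotoped into $D$. Lemma~\ref{lem-spans} gives (N1).

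Let $U\in P$ have genus $k$. The class $v$ is orthogonal to $H_1(U)$, so it is a primitive element of $H_1(F\smin U)$, and $Q_U=Q_v(F\smin U)$. By~\eqref{eqn-split} and lemma~\ref{lem-spans}, the sum in (N2) is at least
\[ (k-1)+(g-k-1)+1=g-1. \]

Let $D\in Q$ have genus $g-1-h$. It is disjoint from a curve representing $v$, so $\mu$ vanishes on it, and $P_D=\sS(D)$. By lemmas~\ref{lem-spans} and~\ref{lem-boundaries}, the sum in (N3) is at least $h+(g-1-h)=g-1$.
\end{proof}

\subsection{Finite cyclic groups}

Propositions~\ref{prp-extension} and~\ref{prp-Z} show that $\ZZ^k$ has type $(k,1)$. In the next proof it matters that the loss for $\ZZ^k$ is no more than $k$.

\begin{prp}\label{prp-cyclic}
Every finite cyclic group $\ZZ/r$ has type $(1,1)$.
\end{prp}

\begin{proof}
View $\mu$ as a homomorphism $H_1(F)\to\ZZ/r$. Let $Q$ be the poset of nonempty finite sets of homomorphisms $H_1(F)\to\ZZ$ which reduce to $\mu$. Such lifts exist, so $Q$ is the poset of faces of a simplex, possibly of infinite dimension, and (N1) holds for every $n$. Take $P=\sS^\mu(F)$ and $n=g-1$. Call $U\in P$ and $y\in Q$ compatible if every member of $y$ vanishes on $H_1(U)$.

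For $U\in P$, the splitting $H_1(F)=H_1(U)\oplus H_1(F\smin U)$ shows that some lift of $\mu$ vanishes on $H_1(U)$. Hence $Q_U$ is again the poset of faces of a nonempty simplex, and (N2) holds.

If $y=\{\lambda_1,\dots,\lambda_k\}$, then $P_y=\sS^\lambda(F)$ for $\lambda=(\lambda_1,\dots,\lambda_k)\colon\pi_1F\to\ZZ^k$. The sum in (N3) is therefore at least $(k-1)+(g-k)=g-1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-acyclic}]
Let $A$ be abelian of rank $r$. The image of any homomorphism $\pi_1F\to A$ is generated by $r$ elements, so it has a series with $r$ cyclic factors. By propositions~\ref{prp-extension}, \ref{prp-Z} and~\ref{prp-cyclic}, the group $A$ has type $(r,1)$. Applying proposition~\ref{prp-extension} along a series for $G$, we find that $G$ has type $(\ell(G),1)$ whenever $\ell(G)$ is finite. Lemma~\ref{lem-boundaries} extends the estimate to all $b\ge1$.
\end{proof}

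\subsection{Arbitrary finite quotients}

This subsection is needed only for theorem~\ref{thm-virtual}. The first lemma is the pigeonhole argument of Dunfield and Thurston \cite[\S6]{DT}.

\begin{lem}\label{lem-pigeon}
Let $\Lambda$ be a group of order $q$. For every $\mu\colon\pi_1F_{q,1}\to\Lambda$ there is a one--holed torus in $F_{q,1}$ on whose fundamental group $\mu$ is trivial.
\end{lem}

\begin{proof}
Choose a maximal family $a_1,\dots,a_k$ of disjoint simple closed curves in $\ker\mu$ with connected complement. Extend it to a system $a_1,\dots,a_q$ with connected complement, and choose disjoint dual curves $b_1,\dots,b_q$. Join the $b_i$ to the base point, in order, by arcs which avoid each other and the curves except at their ends.

With suitable orientations, each product $b_{i+1}\cdots b_j$ is represented by a band sum $w$. This is a simple closed curve which meets each of $a_{i+1},\dots,a_j$ once and misses the other curves $a_l$. Two of the $q+1$ elements $\mu(b_1\cdots b_j)$, $0\le j\le q$, coincide. So some such $w$ lies in $\ker\mu$.

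If $i\ge k$, then $w$ could be added to our maximal family. Hence $i<k$, and a regular neighborhood of $w\cup a_{i+1}$ is the required torus.
\end{proof}

\begin{prp}\label{prp-finite}
A group of order $q$ has type $(0,q+1)$.
\end{prp}

\begin{proof}
We note first that for $0\le k\le g$, the blocks of genus at most $k$ form a subposet of $\sS(F)$ with $\tau\ge k$. Indeed, for $g\ge1$ the contractible poset $\sS(F)$ is built from this subposet by attaching cones on the posets $\sS(F)_{<V}$, where $V$ has genus greater than $k$. These posets have $\tau\ge k$ by~\eqref{eqn-split}.

Put $n=\lfloor g/(q+1)\rfloor$ and argue by induction on $g$. We may assume that $n\ge1$, and then $n\le g-q$. Take $P=\sS^\mu(F)$, and let $Q$ be the opposite of the poset of blocks of genus between $1$ and $g-q$. Call $U$ and $V$ compatible if $U\le V$ as blocks. The observation above gives (N1). If $U$ has genus at most $g-q$, then $Q_U$ has a greatest element. Otherwise $\tau(P_{<U})\ge g-q$. So (N2) holds.

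Let $V\in Q$ have genus $g-q-i$. The observation, applied to $F\smin V$, gives $\tau(Q_{<V})\ge i$. By induction,
\[ \tau(P_V)\ge\lfloor(g-q-i)/(q+1)\rfloor. \]
This proves (N3) when $i\ge1$.

When $i=0$, the element $V$ is minimal in $Q$ and $\tau(P_V)\ge n-1$. By the last sentence of lemma~\ref{lem-nerve}, it is enough to show that $P_V\to P$ is null-homotopic. Lemma~\ref{lem-pigeon} provides a one--holed torus $K$ in $F\smin V$ on which $\mu$ is trivial. Join $K$ to an endpoint of $I$ by an arc $t$ in $F\smin V$. For $U\in P_V$, let $U^+\in P$ be the block obtained by thickening $U\cup t\cup K$. The map $U\mapsto U^+$ preserves order. Moreover $U^+$ contains both $U$ and the fixed block obtained by thickening $I\cup t\cup K$. These two inclusions give the null-homotopy.
\end{proof}

\section{Stabilization}\label{sec-stab}

Let $b\ge1$. Homotopic boundary conditions give homotopy equivalent moduli spaces, so we assume that $\gamma(I)=x_0$. Form $F'=K\cup F$ by gluing an arc in the boundary of a one--holed torus $K$ to $I$. The complementary arc of $\partial K$ is the marked arc of $F'$, and we identify it with $I$ in order to identify $\partial F'$ with $\partial F$. The stabilization map $\sigma$ extends maps to $X$ by the constant $x_0$ on $K$, and it extends diffeomorphisms by the identity.

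\subsection{Filtering by the smallest block}

Let $\tilde X$ be the universal cover of $X$. For $j\ge1$ write
\[ \tilde\sigma_j\colon\sM_{j-1,1}(\tilde X)\lra\sM_{j,1}(\tilde X) \]
for the stabilization map with constant boundary condition.

\begin{prp}\label{prp-transfer}
Suppose that $G$ has type $(c,m)$. Let $e_0=0,e_1,e_2,\dots$ be integers such that $H_d(\tilde\sigma_j)=0$ for $j\ge1$ and $d<e_j$. Then $\sigma\colon\sM_{g,b}(X;\gamma)\to\sM_{g+1,b}(X;\gamma)$ has $H_d(\sigma)=0$ for
\[ d<\min_{0\le j\le g+1}\Big(e_j+\max\big(0,\lfloor(g+1-j-c)/m\rfloor\big)\Big). \]
\end{prp}

\begin{proof}
For $f\in\map(F,X;\gamma)$, write $\sP^f(F)$ and $\sS^f(F)$ for the posets belonging to $f_*\colon\pi_1F\to G$. They depend only on the path component of $f$. Let
\[ Y(F)=\{(f,t)\mid f\in\map(F,X;\gamma),\ t\in|\sP^f(F)|\}, \]
topologized as a disjoint union of products, one for each such path component. Each $\sP^f(F)$ has a least element. Hence the $\Diff(F)$--map $Y(F)\to\map(F,X;\gamma)$ is a weak equivalence.

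Let $Y^j(F)\subset Y(F)$ be the subspace where $t$ lies in the realization of the subposet of blocks of genus at least $j$. This is a finite decreasing invariant filtration, with $Y^0(F)=Y(F)$.

\emph{The filtration quotients.} Fix a block $U$ of genus $j$ and put $V=F\smin U$. The space $Y^j(F)$ is obtained from $Y^{j+1}(F)$ by attaching cones, indexed by the classes of blocks of genus $j$. These classes form one orbit. By excision and Shapiro's lemma, the $\Diff(F)$--equivariant homology of $(Y^j(F),Y^{j+1}(F))$ is the $\Diff(U)\times\Diff(V)$--equivariant homology of the pair
\begin{equation}\label{eqn-pair}
\big(\{(f,t)\mid f_*\pi_1U=1,\ t\in|\sP^f(V)|\},\ \{(f,t)\mid f_*\pi_1U=1,\ t\in|\sS^f(V)|\}\big).
\end{equation}

Let $B_V$ be the Borel construction for $\Diff(V)$ acting on the space of maps $V\to X$ which agree with $\gamma$ on $V\cap\partial F$. Restriction of maps to $V$ is a fibration. It exhibits the Borel construction on~\eqref{eqn-pair} as a fibration of pairs over $B_V$, whose fiber over $f'\colon V\to X$ is
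\begin{equation}\label{eqn-fiber}
\sM^0_{j,1}(X;\gamma')\times\big(|\sP^{f'}(V)|,|\sS^{f'}(V)|\big).
\end{equation}
Here the loop $\gamma'$ is constant on $I$ and equal to $f'$ on $U\cap V$. The superscript $0$ indicates the components of those maps which are trivial on $\pi_1$.

If $\gamma'$ is not null-homotopic, the first factor of~\eqref{eqn-fiber} is empty. Otherwise, lifting to $\tilde X$ and choosing a null-homotopy of $\gamma'$ relative to $I$ gives an equivalence $\sM^0_{j,1}(X;\gamma')\simeq\sM_{j,1}(\tilde X)$. This equivalence is compatible with stabilization. The second factor of~\eqref{eqn-fiber} has the homology of $T(\sS^{f'}(V))$, because $\sP^{f'}(V)$ is the cone on $\sS^{f'}(V)$.

\emph{The effect of $\sigma$.} Sending a block $U\subset F$ to $K\cup U\subset F'$ lifts $\sigma$ to an equivariant map $Y(F)\to Y(F')$, which takes $Y^{j-1}(F)$ to $Y^j(F')$ for $j\ge1$. So the mapping cone of $\sigma$ on chains has a finite filtration, with one quotient for each $j$ such that $0\le j\le g+1$.

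Let $j\ge1$, and let $U\subset F$ have genus $j-1$. The blocks $U\subset F$ and $K\cup U\subset F'$ have the same complement $V$, of genus $g+1-j$. The $j$th quotient is therefore the mapping cone of a map of fibrations of pairs over $B_V$. On the nonempty fibers~\eqref{eqn-fiber} this map is $\tilde\sigma_j\times\mathrm{id}$. By lemma~\ref{lem-boundaries} and the K\"unneth theorem, its mapping cone on each fiber has no homology in degrees less than
\[ e_j+\max\big(0,\lfloor(g+1-j-c)/m\rfloor\big). \]
By the Serre spectral sequence, the same holds for the $j$th quotient.

For $j=0$, the quotient is the equivariant chain complex of $(Y^0(F'),Y^1(F'))$. The same bound, with $e_0=0$, follows from~\eqref{eqn-fiber} applied to $F'$.
\end{proof}

\subsection{Using stability in the simply connected case}

For a simply connected background space, Randal-Williams \cite[\S1.3]{RW} proves the following about the two ways of attaching a pair of pants to a surface of genus $h$. The map which adds a boundary circle is bijective on $H_d$ for $3d\le2h$. The map which joins two boundary circles is bijective for $3d\le2h-2$ and surjective for $3d\le2h+1$. Since $\tilde\sigma_j$ is the composite of two such maps with $h=j-1$, we get $H_d(\tilde\sigma_j)=0$ for $3d\le2j-2$.

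If $X$ is aspherical, then $H_d(\tilde\sigma_j)=H_d(\Gamma_{j,1},\Gamma_{j-1,1};\ZZ)$, and this group vanishes for $3d\le2j-1$ by \cite[Thm.~B(i)]{GKRW}. In all cases we may therefore take
\begin{equation}\label{eqn-ej}
e_j=\lceil(2j-1+\ep)/3\rceil\qquad(j\ge0).
\end{equation}

\begin{proof}[Proof of theorem~\ref{thm-stability}]
We may assume that $\ell=\ell(G)$ is finite, so that $G$ has type $(\ell,1)$. Put $k=g+1-\ell$. If $H_d(\sigma)\ne0$, then proposition~\ref{prp-transfer} and~\eqref{eqn-ej} show that for some $j$
\[ 3d\ \ge\ 2j-1+\ep+3\max(0,k-j)\ \ge\ 2k-1+\ep\ =\ 2(g-\ell)+\ep+1. \qedhere \]
\end{proof}

\begin{cor}\label{cor-virtual}
Let $G$, $q$ and $\ell$ be as in theorem~\ref{thm-virtual}. Then $H_d(\sigma)=0$ for $(q+1)(d+1)\le g+1-\ell$.
\end{cor}

\begin{proof}
Put $m=q+1\ge3$. The group $G$ has type $(\ell,m)$ by theorem~\ref{thm-acyclic} and propositions~\ref{prp-finite} and~\ref{prp-extension}. By~\eqref{eqn-ej} we have $e_j\ge\lceil j/m\rceil$. The minimum in proposition~\ref{prp-transfer} is therefore at least $\lfloor(g+1-\ell)/m\rfloor$.
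\end{proof}

\section{Passage to the infinite loop space}\label{sec-proof}

To prove theorems~\ref{thm-main} and~\ref{thm-virtual}, it suffices to show that $H_d(\alpha)=0$ in the range where surjectivity is claimed. Call this range $R(g)$. It is the range of theorem~\ref{thm-stability} or of corollary~\ref{cor-virtual}, respectively. It increases with $g$ and is independent of $b$.

\subsection{Surfaces with boundary}\label{subsec-boundary}

Let $\sC$ be the cobordism category of oriented surfaces with a map to $X$. By \cite{GMTW} there is a weak equivalence $\Omega B\sC\simeq\Omega^\infty(\CP\wedge X_+)$. A point of $\sM_{g,b}(X;\gamma)$ is a morphism from $\emptyset$ to $(\partial F,\gamma)$, and so it defines a path in $B\sC$. When $\gamma$ is null-homologous, we can close this path to a loop by a fixed morphism from $(\partial F,\gamma)$ to $\emptyset$. We then translate by a multiple of the class of a constant sphere so as to land in $E(X)$. This defines $\alpha$. A different choice of closing morphism changes $\alpha$ by a translation.

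Let $b\ge1$. We apply \cite[Thm.~1.5]{GRW} to the tangential structure $B\mathrm{SO}(2)\times X\to B\mathrm{O}(2)$. The moduli space in that theorem consists of the surfaces with boundary $(\partial F,\gamma)$ whose structure map is $1$--connected. In our notation it is $\coprod_g\sM^s_{g,b}(X;\gamma)$. It is nonempty, because $G$ is finitely generated and $\gamma$ is null-homologous. The stabilization used there attaches a collar with one handle, and we may take it to be $\sigma$.

The theorem then says that the map to $\Omega B\sC$ extends to a homology equivalence
\[ \ZZ\times\operatorname*{hocolim}_{k}\sM^s_{k,b}(X;\gamma)\lra\Omega^\infty(\CP\wedge X_+). \]
The factor $\ZZ$ is detected by the Euler characteristic. Hence $\alpha$ factors as
\[ \sM^s_{g,b}(X;\gamma)\lra\operatorname*{hocolim}_{k\ge g}\sM^s_{k,b}(X;\gamma)\lra E(X), \]
where the second arrow is a homology equivalence.

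Stabilization does not change the image of $\pi_1F$ in $G$. The relative homology of $\sigma$ restricted to the spaces $\sM^s$ is therefore a direct summand of $H_*(\sigma)$. By section~\ref{sec-stab}, the first arrow has no relative homology in the range $R(g)$. This proves both theorems for $b\ge1$.

\subsection{Closed surfaces}

Let $F=F_{g,0}$. We use the resolution by disks of Randal-Williams \cite[\S11]{RW}. Let $A_p$ be the space of orientation preserving embeddings of $p+1$ disjoint numbered disks in $F$. Forgetting disks makes $A_\bullet$ into a semi-simplicial space, and its realization is weakly contractible. Let $\map^s(F,X)$ be the space of maps which are surjective on $\pi_1$. Then
\[ Z_p=\big(A_p\times\map^s(F,X)\big)_{h\Diff(F)} \]
defines a semi-simplicial space with $|Z_\bullet|\simeq\sM^s_{g,0}(X)$. The map $\alpha$, together with evaluation at the centers of the disks, gives a semi-simplicial map
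\[ u_\bullet\colon Z_\bullet\lra E(X)\times X^{\bullet+1}. \]
Since $|X^{\bullet+1}|$ is weakly contractible, $|u_\bullet|$ is a model for $\alpha$.

The group $\Diff(F)$ acts transitively on $A_p$, with stabilizer $\Diff(F_{g,p+1})$. Removing disks on which a map is constant does not affect its surjectivity on $\pi_1$. So the homotopy fiber of $Z_p\to X^{p+1}$ is $\sM^s_{g,p+1}(X)$, with constant boundary condition. The map induced by $u_p$ on homotopy fibers over $X^{p+1}$ is the map $\alpha$ for that space, with the disks as closing morphism.

By section~\ref{subsec-boundary} and the Serre spectral sequence, $H_d(u_p)=0$ in the range $R(g)$ for every $p$. The skeletal spectral sequence gives the same conclusion for $|u_\bullet|$. This completes the proof of theorems~\ref{thm-main} and~\ref{thm-virtual}. \qed

\subsection{Limits to further improvement}\label{subsec-limits}

\begin{prp}
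\leavevmode
\begin{itemize}
\item[(i)] For every $X$ and every $g\ge2$, the map $\alpha$ is not surjective on rational homology in degree $2\lfloor g/3\rfloor+2$.
\item[(ii)] If $X$ is a torus of dimension $\ell\ge1$, $b=0$ and $g=\ell-1$, then $\alpha$ is not surjective on $H_0$.
\item[(iii)] If $X$ is a closed oriented surface of genus two and $b=0$, then $\alpha$ is not surjective on $H_0$ for any $g$.
\end{itemize}
\end{prp}

\begin{proof}
(i) Morita \cite{Morita} proved that in $H^*(\Gamma_{g,0};\QQ)$ every $\kappa_i$ is a polynomial in $\kappa_1,\dots,\kappa_{\lfloor g/3\rfloor}$. So a nonzero element of $\QQ[\kappa_1,\kappa_2,\dots]$ of degree $2\lfloor g/3\rfloor+2$ vanishes on $B\Gamma_{g,0}$, and hence on $\sM^s_{g,b}(X;\gamma)$. It is nonzero on $E(X)$, because $E(X)$ retracts onto the space $E(x_0)$, whose rational cohomology is $\QQ[\kappa_1,\kappa_2,\dots]$.

(ii) On components, $\alpha$ sends $f$ to $f_*[F]\in H_2(X)$. Suppose that $f$ is surjective on $\pi_1$ and that $f_*[F]=0$. Then $f^*H^1(X;\QQ)$ is an isotropic subspace of $H^1(F;\QQ)$ of dimension $\ell$. This forces $g\ge\ell$.

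(iii) By Kneser's inequality, a map $F_{g,0}\to X$ of degree $k\ne0$ has $|k|\le g-1$. So only finitely many components of $E(X)$ are hit.
\end{proof}

Part (i) shows that the slope in theorem~\ref{thm-main} is optimal for each $X$. Part (ii) shows that $\ell$ cannot be replaced by $\ell-1$. Part (iii) shows that some hypothesis on $G$ is necessary.

\appendix
\section{More about posets}

\subsection{A nerve lemma}

The following is a homological version of the nerve theorem for posets of Mirzaii and van der Kallen \cite{MvK}. The \emph{height} of an element is the supremum of the lengths of the chains ending in it.

\begin{lem}\label{lem-nerve}
Let $P$ and $Q$ be posets in which every element has finite height. Let $W\subset P\times Q$ be closed under passing to smaller elements in either variable, and put
\[ Q_x=\{y\mid(x,y)\in W\},\qquad P_y=\{x\mid(x,y)\in W\}. \]
If \textup{(N1)}, \textup{(N2)} and \textup{(N3)} hold, then $\tau(P)\ge n$. For minimal $y\in Q$, condition \textup{(N3)} may be replaced by the requirement that $\tau(P_y)\ge n-1$ and that $P_y\to P$ be zero on reduced homology.
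\end{lem}

\begin{proof}
Let $C\subset T(P)\otimes T(Q)$ be the subcomplex spanned by the products $s\otimes s'$ of chains with $s\times s'\subset W$. Either chain may be empty. By the K\"unneth theorem, $\tau(C'\otimes C'')\ge\tau(C')+\tau(C'')$ for complexes of free abelian groups that are bounded below. We write $[1]$ for a shift up by one degree.

Filter $C$ by the height of the greatest element of $s$, starting with the terms where $s$ is empty. The first stage is $T(Q)$. The later quotients are direct sums of the complexes $T(P_{<x})\otimes T(Q_x)[1]$. By (N1) and (N2) we get $\tau(C)\ge n$.

Now filter $C$ in the same way using $s'$. The first stage is $T(P)$. The later quotients are direct sums of the complexes $T(P_y)\otimes T(Q_{<y})[1]$. By (N3) we get $\tau(C/T(P))\ge n+1$. The exact sequence
\[ H_{i+1}(C/T(P))\stackrel{\partial}{\lra}H_i(T(P))\lra H_i(C) \]
then gives $\tau(P)\ge n$.

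Under the modified hypothesis we still have $\tau(C/T(P))\ge n$. Moreover $H_n(C/T(P))$ is generated by the images of the groups $H_{n-1}(T(P_y))$ with $y$ minimal, since these come from the lowest stage of the filtration of $C/T(P)$. On such a group, $\partial$ is induced up to sign by the inclusion $P_y\to P$. So $\partial$ vanishes for $i=n-1$, and the conclusion is unchanged.
\end{proof}

\end{document}
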